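\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\sA}{\mathsf{A}}\newcommand{\sB}{\mathsf{B}}\newcommand{\sD}{\mathsf{D}}
\newcommand{\sH}{\mathsf{H}}\newcommand{\sK}{\mathsf{K}}\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\bP}{\mathbb{P}}\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}\newcommand{\Mbar}{\overline{M}}
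\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\susp}{\mathsf{susp}}
\DeclareMathOperator{\RG}{\mathsf{R}\Gamma}
\renewcommand{\leq}{\leqslant}\renewcommand{\geq}{\geqslant}

\title[Functorially finite hearts and tilting bundles]{Functorially finite hearts, tilting bundles on blow-ups and flips, and toric varieties of Picard number three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety and $Z$ a smooth subvariety, both with tilting bundles. We show that the blow-up of $X$ along $Z$ has a tilting bundle. This extends to all dimensions a theorem of Hille and Perling on surfaces, and gives tilting bundles on $\Mbar_{0,n}$ and on wonderful models. The proof rests on the fact that tilting bundles correspond to functorially finite hearts containing all skyscraper sheaves. The method also applies to standard flips. We deduce that every smooth projective toric variety of Picard number three has a tilting bundle, including Efimov's counterexamples to King's conjecture.
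\end{abstract}

\maketitle

{\small\setcounter{tocdepth}{1}\tableofcontents}

\section*{Introduction}

A tilting bundle on a smooth projective variety identifies its derived category with that of a finite-dimensional algebra \cite{Baer,Bondal}. Full exceptional collections are much easier to find than tilting bundles, because they can be transported along blow-ups and flips \cite{Orlov,BO,BFR}. The semiorthogonal components which appear in this process are linked by higher extension groups, so the collections obtained are usually not strong.

Toric varieties show the difference clearly. Every smooth projective toric variety has a full exceptional collection \cite{Kawamata}. King \cite{King} conjectured that it also has a tilting bundle which is a sum of line bundles. This holds in Picard number at most two \cite{CMR}, for certain families of Picard number three \cite{LM}, and for Fano varieties of dimension at most four, see \cite{PN}. It fails for a surface found by Hille and Perling \cite{HP06}, and Efimov \cite{Efimov} showed that it already fails for Fano varieties of Picard number three. One can repair the conjecture by enlarging the category \cite{Cox}. For the derived category itself, the problem that remains is whether a tilting bundle exists once summands of higher rank are allowed.

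Hille and Perling \cite{HP14} solved this problem in dimension two. They constructed tilting bundles on all rational surfaces by following a sequence of blow-ups of points. Our first theorem shows that the restriction on the dimension is unnecessary.

\begin{introtheorem}[Corollary~\ref{cor:blow-up}]\label{A}
Let $X$ be a smooth projective variety and $Z\subset X$ a smooth subvariety. If $X$ and $Z$ have tilting bundles, then so does the blow-up of $X$ along $Z$.
\end{introtheorem}

Since the output is again a vector bundle, the theorem can be iterated. Full exceptional collections on the moduli space $\Mbar_{0,n}$ of stable rational curves were constructed in \cite{MS,CT}. To our knowledge, no tilting bundle was known for general $n$.

\begin{introtheorem}[Corollary~\ref{cor:examples}]\label{B}
The following varieties have tilting bundles: $\Mbar_{0,n}$ for all $n\geq 3$; the wonderful models of arrangements of linear subspaces of a projective space; and the Fulton--MacPherson spaces $X[n]$ of a smooth projective variety $X$ with a tilting bundle.
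\end{introtheorem}

Theorem~\ref{A} is a special case of a result on standard flips, Theorem~\ref{thm:flip}. With it we solve the toric problem in the smallest Picard number for which King's conjecture fails.

\begin{introtheorem}[Theorem~\ref{thm:toric}]\label{C}
Every smooth projective toric variety of Picard number at most three has a tilting bundle.
\end{introtheorem}

We also show that every smooth complete toric variety is dominated by one with a tilting bundle. We do not solve the toric problem in arbitrary Picard number; Remark~\ref{rem:limit} explains where the method stops.

We never write these tilting bundles down. Coelho Sim\~oes, Pauksztello and Ploog \cite{CSPP}, extending work of Bondarko \cite{Bondarko19}, showed that the heart of a bounded t-structure in a saturated category has enough projectives exactly when it is covariantly finite. They used this to compare simple-minded collections with simple-minded systems. Approximation properties pass easily through a semiorthogonal decomposition, so their theorem supplies projective objects in a glued heart. It then remains to recognise when these objects are vector bundles.

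\begin{introtheorem}[Theorem~\ref{thm:hearts}]\label{D}
Let $X$ be a smooth projective variety and $\sH$ the heart of a bounded t-structure in $\sD^b(\mathsf{coh}\,X)$. Then $\sH$ is the heart associated with a tilting bundle if and only if it is functorially finite and contains the skyscraper sheaves of all closed points.
\end{introtheorem}

Several ingredients have precedents. Gluing of t-structures goes back to \cite{BBD}, and gluing of silting objects is developed in \cite{AI,LVY}. Testing local freeness against points is standard, see \cite{BM}. The complexes $G_x$ in Section~\ref{sec:flips} are analogues of Bridgeland's perverse point sheaves \cite{Bridgeland,VdB}, and the hypothesis of Theorem~\ref{thm:flip}(1) is a window condition as in \cite{HL}. In recent work, Tomonaga \cite{Tomonaga} studies tilting bundles in relative dimension one by means of simple-minded collections, and Hanihara and Nakajima \cite{HN} construct noncommutative crepant resolutions from bundles of higher rank.

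The article is organised as follows. Section~\ref{sec:prelim} collects the results we quote. In Section~\ref{sec:hearts} we prove Theorem~\ref{D} and turn it into a criterion for semiorthogonal decompositions. Section~\ref{sec:flips} verifies the criterion for flips and blow-ups. Theorem~\ref{B} is proved in Section~\ref{sec:wonderful} and Theorem~\ref{C} in Section~\ref{sec:toric}.

\subsection*{Notation convention}
Varieties are irreducible and defined over an algebraically closed field $\kk$ of characteristic zero, and points are closed. We write $\sD(X)=\sD^b(\mathsf{coh}\,X)$, with shift $\Sigma$ and standard aisle $\sD^{\leq0}(X)$. All functors are derived. A sheaf on a closed subvariety is identified with its direct image.

\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a smooth projective variety. The category $\sD(X)$ is Hom-finite, Krull--Schmidt and saturated, and it is the thick closure of a single object \cite{BK,BvdB}.

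\subsection{Approximations and adjacent structures}
For subcategories $\sA$ and $\sB$, let $\sA*\sB$ consist of the objects $d$ occurring in a triangle $a\to d\to b\to\Sigma a$ with $a\in\sA$ and $b\in\sB$. We write $\susp t$ for the smallest subcategory which contains $t$ and is closed under $\Sigma$, extensions and summands.

A \emph{left $\sA$-approximation} of $d$ is a morphism $d\to a$, with $a\in\sA$, through which all morphisms from $d$ to $\sA$ factor. If these always exist, $\sA$ is \emph{covariantly finite}. The dual notion is \emph{contravariantly finite}, and \emph{functorially finite} means both.

Let $(\sU,\sV)$ be a pair of subcategories closed under summands, with $\Hom(\sU,\sV)=0$ and $\sD(X)=\sU*\sV$. It is a \emph{t-structure} if $\Sigma\sU\subseteq\sU$; its \emph{aisle} is $\sU$ and its \emph{heart} is $\sU\cap\Sigma\sV$. It is a \emph{co-t-structure} if $\Sigma\sV\subseteq\sV$; its \emph{coheart} is $\Sigma\sU\cap\sV$. In both cases it is \emph{bounded} if every object lies in a shift of $\sU$ and in a shift of $\sV$. The coheart of a bounded co-t-structure generates $\sD(X)$ as a thick subcategory \cite{Bondarko10}.

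\begin{lemma}\label{lem:approx}
Let $\sA$ and $\sB$ be additive subcategories of $\sD(X)$.
\begin{enumerate}
\item {\rm(\cite[Theorem 1.3]{Chen} and its dual)} If $\sA$ and $\sB$ are functorially finite, then so is $\sA*\sB$.
\item {\rm(\cite[Proposition 2.3]{IY})} If $\sA$ is contravariantly finite and closed under $\Sigma$, extensions and summands, then $(\sA,\sA^\perp)$ is a t-structure.
\end{enumerate}
\end{lemma}

\begin{theorem}[{\cite[Theorem C and Section 2]{CSPP}}]\label{thm:CSPP}
For a bounded t-structure $(\sU,\sV)$ in $\sD(X)$ with heart $\sH$, the following are equivalent:
\begin{enumerate}
\item $\sH$ is covariantly finite in $\sD(X)$;
\item $\sH$ has enough projectives;
\item $({}^\perp\sU,\sU)$ is a co-t-structure.
\end{enumerate}
Dually, $\sH$ is contravariantly finite if and only if it has enough injectives.
\end{theorem}

\subsection{Tilting objects and points}
An object $T$ is \emph{tilting} if it generates $\sD(X)$ as a thick subcategory and $\Hom(T,\Sigma^sT)=0$ for $s\neq0$. Then $\Lambda=\End(T)$ has finite global dimension and $\sD(X)\simeq\sD^b(\mathsf{mod}\,\Lambda)$. The standard t-structure on the right gives a bounded t-structure with heart $\sH_T\simeq\mathsf{mod}\,\Lambda$ and aisle
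\[
\sU_T=\{d\mid\Hom(T,\Sigma^sd)=0\text{ for all }s>0\}=\susp T.
\]
This aisle is functorially finite. Right approximations come from the truncation functor, and left approximations from the brutal truncation of a projective resolution. If $T$ is a vector bundle, then $\cO_x\in\sH_T$ for every point $x$.

\begin{lemma}\label{lem:points}
For $d\in\sD(X)$ and $x\in X$, put $I_x=\{s\in\bZ\mid\Hom(d,\Sigma^s\cO_x)\neq0\}$.
\begin{enumerate}
\item We have $d\in\sD^{\leq0}(X)$ if and only if no $I_x$ contains a negative integer.
\item The object $d$ is a vector bundle if and only if $I_x\subseteq\{0\}$ for all $x$.
\item Let $F\subset X$ be closed of codimension greater than $m$. If $I_x\subseteq\{0\}$ for $x\notin F$ and $I_x\subseteq[0,m]$ for $x\in F$, then $d$ is a sheaf.
\end{enumerate}
\end{lemma}

\begin{proof}
The minimal free resolution of $d$ at $x$ has a nonzero term in degree $-s$ exactly when $s\in I_x$. This gives (1) and (2). In (3), the cohomology of $d$ in negative degrees is supported in $F$. Suppose it is nonzero, and localise at a generic point of its support. We obtain a complex of free modules in degrees $[-m,0]$, over a regular local ring of dimension greater than $m$, whose negative cohomology is nonzero and of finite length. This contradicts the acyclicity lemma \cite[Lemme 1.8]{PS}.
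\end{proof}

\subsection{Blow-ups and standard flips}

\begin{definition}\label{def:flip}
A \emph{standard flip of type $(a,b)$ over $Z$}, where $a\geq b\geq0$ and $a\geq1$, is a diagram
\[
X\stackrel{p}{\longleftarrow}W\stackrel{q}{\longrightarrow}X'
\]
of smooth projective varieties with the following properties.
\begin{enumerate}
\item There are subvarieties $F\subset X$ and $F'\subset X'$ which are projectivisations of vector bundles on a smooth projective variety $Z$, with fibres $F_z\simeq\bP^a$ and $F'_z\simeq\bP^b$.
\item The maps $p$ and $q$ are the blow-ups of $F$ and $F'$. They have the same exceptional divisor $E=F\times_ZF'$, on which they restrict to the projections.
\end{enumerate}
We always assume in addition that there is a line bundle $L$ on $X$ of degree one on the fibres $F_z$.
\end{definition}

Thus $F$ has codimension $b+1$, and $\cO(E)$ restricts to $\cO(-1,-1)$ on $F_z\times F'_z$. If $b=0$, then $p$ is an isomorphism and $X$ is the blow-up of $X'$ along $Z$; here $L=\cO(-E)$ will do.

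Write $\rho\colon F\to Z$ for the projection and $\iota\colon F\to X$ for the inclusion, and set
\[
\Psi=p_*q^*\colon\sD(X')\to\sD(X),\qquad
\Phi_m=\iota_*\rho^*(-)\otimes L^m\colon\sD(Z)\to\sD(X).
\]
In a semiorthogonal decomposition, our convention is that there are no nonzero morphisms from right to left.

\begin{theorem}[{\cite{Orlov,BO}, \cite[Theorem A]{BFR}}]\label{thm:sod}
The functors $\Psi$ and $\Phi_m$, for $b-a\leq m\leq-1$, are fully faithful, and there is a semiorthogonal decomposition
\[
\sD(X)=\langle\Phi_{b-a}\sD(Z),\ldots,\Phi_{-1}\sD(Z),\Psi\sD(X')\rangle.
\]
\end{theorem}

We need two standard computations. The first is Bott's formula: for $0\leq i\leq n$,
\begin{equation}\label{bott}
H^s(\bP^n,\Omega^i(t))\neq0\ \Longrightarrow\ (s=0,\ t>i)\ \text{ or }\ (s=i,\ t=0)\ \text{ or }\ (s=n,\ t<i-n).
\end{equation}

\begin{lemma}\label{lem:tor}
Let $f\colon\widetilde Y\to Y$ be the blow-up of a smooth variety along a smooth subvariety $C$ of codimension $c+1$, with exceptional divisor $\pi\colon E\to C$. If $G$ is a coherent sheaf on $C$, then $f^*G$ is an iterated extension of the objects
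\[
\Sigma^h\bigl(\pi^*G\otimes\Omega^h_{E/C}\otimes\cO_E(-hE)\bigr),\qquad0\leq h\leq c.
\]
\end{lemma}

\begin{proof}
The functor $G\mapsto f^*G$ is an integral functor $\sD(C)\to\sD(\widetilde Y)$. The cohomology sheaves of its kernel are the sheaves $\mathcal{T}or_h^Y(\cO_C,\cO_{\widetilde Y})$ on $C\times_Y\widetilde Y=E$. These equal $\Omega^h_{E/C}\otimes\cO_E(-hE)$ by \cite[Proposition 11.12]{Huybrechts}. Now filter the kernel by its truncations.
\end{proof}

\section{Hearts containing the points}\label{sec:hearts}

In this section we prove Theorem~\ref{D} and apply it to hearts glued along a semiorthogonal decomposition. We begin by extracting a generator from Theorem~\ref{thm:CSPP}.

\begin{proposition}\label{prop:generator}
Let $(\sU,\sV)$ be a bounded t-structure in $\sD(X)$ with covariantly finite heart, and suppose $\sU\subseteq\sD^{\leq0}(X)$. Then there is an object $T\in\sU$ which generates $\sD(X)$ and satisfies $\Hom(T,\Sigma^s\sU)=0$ for all $s>0$.
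\end{proposition}

\begin{proof}
By Theorem~\ref{thm:CSPP}, the pair $({}^\perp\sU,\sU)$ is a co-t-structure. We check that it is bounded. Any object $d$ lies in a shift of $\sU$, because $(\sU,\sV)$ is bounded. As $X$ is smooth and projective, $\Hom(d,\Sigma^N\sD^{\leq0}(X))=0$ for $N\gg0$. Hence $d$ also lies in a shift of ${}^\perp\sU$.

It follows that the coheart $\sU\cap{}^\perp(\Sigma\sU)$ generates $\sD(X)$. A generator of $\sD(X)$ lies in the thick closure of finitely many objects of the coheart. Let $T$ be their direct sum.
\end{proof}

\begin{theorem}[Theorem~\ref{D}]\label{thm:hearts}
For a bounded t-structure $(\sU,\sV)$ in $\sD(X)$ with heart $\sH$, the following are equivalent:
\begin{enumerate}
\item $\sH=\sH_T$ for a tilting bundle $T$;
\item $\sH$ is functorially finite and contains $\cO_x$ for all $x\in X$;
\item $\sH$ is covariantly finite and contains $\cO_x$ for all $x\in X$.
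\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Longrightarrow(2)$. The heart $\sH_T$ contains the skyscraper sheaves. It has enough projectives and injectives, so it is functorially finite by Theorem~\ref{thm:CSPP}. The implication $(2)\Longrightarrow(3)$ is trivial.

$(3)\Longrightarrow(1)$. Since $\cO_x\in\sH$, we have $\Hom(\sU,\Sigma^s\cO_x)=0$ for $s<0$. By Lemma~\ref{lem:points}(1), $\sU\subseteq\sD^{\leq0}(X)$. Let $T$ be as in Proposition~\ref{prop:generator}. Then $\Hom(T,\Sigma^s\cO_x)$ vanishes for $s<0$ because $T\in\sU$, and for $s>0$ because $\cO_x\in\sU$. So $T$ is a vector bundle by Lemma~\ref{lem:points}(2).

The positive self-extensions of $T$ vanish by construction, and the negative ones vanish because $T$ is a sheaf. Hence $T$ is tilting. Finally, $\sU\subseteq\sU_T=\susp T\subseteq\sU$, so $\sH=\sH_T$.
\end{proof}

Now let $X_1,\ldots,X_r$ be smooth projective varieties with tilting objects $T_1,\ldots,T_r$. Suppose we are given fully faithful exact functors $\Theta_i\colon\sD(X_i)\to\sD(X)$ and a semiorthogonal decomposition
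\begin{equation}\label{sod}
\sD(X)=\langle\Theta_1\sD(X_1),\ldots,\Theta_r\sD(X_r)\rangle.
\end{equation}
Each object $d$ has a canonical filtration with factors $\Theta_rd_r,\ldots,\Theta_1d_1$. We call $d_i\in\sD(X_i)$ the \emph{components} of $d$; the functors $d\mapsto d_i$ are exact. The \emph{glued aisle} is
\[
\sU=\{d\mid d_i\in\sU_{T_i}\text{ for all }i\}=\Theta_r\sU_{T_r}*\cdots*\Theta_1\sU_{T_1}.
\]

\begin{lemma}\label{lem:glued}
We have $\sU=\susp(\Theta_1T_1\oplus\cdots\oplus\Theta_rT_r)$, and $\sU$ is the aisle of a bounded t-structure with covariantly finite heart.
\end{lemma}

\begin{proof}
The first description of $\sU$ shows that it is closed under $\Sigma$, extensions and summands. Together with the second description, this gives the stated equality.

Each $\Theta_i\sD(X_i)$ is saturated, hence admissible \cite{BK}. Since $\sU_{T_i}$ is functorially finite in $\sD(X_i)$, its image is functorially finite in $\sD(X)$. By Lemma~\ref{lem:approx}, $\sU$ is functorially finite and $(\sU,\sU^\perp)$ is a t-structure.

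Let $d\in\sD(X)$ and $N\gg0$. All components of $\Sigma^Nd$ lie in the respective aisles, so $\Sigma^Nd\in\sU$. Moreover, $\Hom(\Sigma^j\Theta_iT_i,\Sigma^{-N}d)=0$ for all $i$ and all $j\geq0$, so $\Sigma^{-N}d\in\sU^\perp$. Thus the t-structure is bounded.

Finally, let $d\to u$ be a left $\sU$-approximation and $u\to h$ the truncation of $u$ to the heart. The composite $d\to h$ is a left approximation by the heart.
\end{proof}

\begin{corollary}\label{cor:criterion}
In the situation of \eqref{sod}, suppose that $\Theta_iT_i\in\sD^{\leq0}(X)$ for all $i$.
\begin{enumerate}
\item If $\cO_x\in\sU$ for all $x$, then $\sU=\sU_T$ for a tilting bundle $T$.
\item Let $F\subset X$ be closed of codimension greater than $m\geq 0$. If $\cO_x\in\sU$ for $x\notin F$ and $\Sigma^m\cO_x\in\sU$ for $x\in F$, then $X$ has a tilting sheaf.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:glued}, $\sU\subseteq\sD^{\leq0}(X)$. Hence $\Hom(\sU,\Sigma^s\cO_x)=0$ for $s<0$. In case (1), the heart therefore contains every $\cO_x$, and Theorem~\ref{thm:hearts} applies. In case (2), the object $T$ of Proposition~\ref{prop:generator} satisfies the hypotheses of Lemma~\ref{lem:points}(3). So it is a sheaf, and has no negative self-extensions.
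\end{proof}

No extension group between different terms of \eqref{sod} occurs in the hypotheses. As an illustration, we recover a known fact which is needed later; cf.\ \cite{CMR,Novakovic}.

\begin{example}\label{ex:bundle}
Let $\rho\colon X\to Z$ be the projectivisation of a vector bundle of rank $a+1$, and suppose $Z$ has a tilting bundle. By \cite{Orlov}, the functors $\rho^*(-)\otimes\cO(-i)$, for $0\leq i\leq a$, give a semiorthogonal decomposition of $\sD(X)$. They send bundles to bundles, and $\cO_z$ to the sheaf $\cO(-i)$ on the fibre over $z$. These sheaves therefore lie in the glued aisle. The Koszul complex resolves any point of the fibre by direct sums of them. By Corollary~\ref{cor:criterion}(1), $X$ has a tilting bundle.
\end{example}

\section{Blow-ups and flips}\label{sec:flips}

Fix a standard flip as in Definition~\ref{def:flip}. The goal of this section is the following theorem.

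\begin{theorem}\label{thm:flip}
Suppose that $Z$ has a tilting bundle, and let $T'$ be a tilting bundle on $X'$.
\begin{enumerate}
\item If the restriction of $T'$ to each fibre $F'_z$ is a direct sum of line bundles among $\cO(-b),\ldots,\cO(-1),\cO$, then $X$ has a tilting bundle with $\Psi T'$ as a direct summand.
\item Without any condition on these restrictions, $X$ has a tilting sheaf.
\end{enumerate}
\end{theorem}

We first determine the components of a skyscraper sheaf with respect to Theorem~\ref{thm:sod}. This step does not involve the tilting bundles. We then apply Corollary~\ref{cor:criterion}.

\subsection{The components of a point}
The right adjoint of $\Psi$ is $\Psi^!=q_*\bigl(p^*(-)\otimes\cO(bE)\bigr)$. The component of $\cO_x$ in $\sD(X')$ is
\[
G_x=\Psi^!\cO_x.
\]
If $x\notin F$, then $G_x$ is the skyscraper sheaf at the corresponding point of $X'$ and $\Psi G_x\simeq\cO_x$, so the other components vanish. For the rest of this subsection, let $x\in F$ and $z=\rho(x)$.

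\begin{lemma}\label{lem:G}
The complex $G_x$ is an iterated extension of the objects $\Sigma^i\Omega^i_{F'_z}(i-b)$ for $0\leq i\leq b$.
\end{lemma}

\begin{proof}
The fibre $p^{-1}(x)=\{x\}\times F'_z$ is mapped isomorphically onto $F'_z$ by $q$, and $\cO(E)$ restricts to $\cO(-1)$ on it. Apply Lemma~\ref{lem:tor} to $p$ and $\cO_x$, and tensor with $\cO(bE)$.
\end{proof}

Let $\sK$ be the subcategory of objects $d\in\sD(X)$ which are supported on $F_z$ and satisfy
\[
H^s(X,d\otimes L^j)=0\qquad\text{for all }s>0\text{ and }1\leq j\leq a-b.
\]
It contains $\cO_x$ and is closed under $\Sigma$ and extensions. In particular, the cone of a morphism in $\sK$ lies in $\sK$.

\begin{lemma}\label{lem:K}
We have $\Psi G_x\in\sK$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:tor} to $q$ and to each sheaf in Lemma~\ref{lem:G}. We find that $q^*G_x$ is an iterated extension of the objects
\[
\Sigma^{h+i}\bigl(\Omega^h_{F_z}(h)\boxtimes\Omega^i_{F'_z}(h+i-b)\bigr),\qquad0\leq h\leq a,\quad0\leq i\leq b,
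\]
which are supported on $F_z\times F'_z\subset W$. Hence $\Psi G_x$ is supported on $F_z$.

By the projection formula, $\RG(X,\Psi G_x\otimes L^j)=\RG(W,q^*G_x\otimes p^*L^j)$. The line bundle $p^*L^j$ restricts to $\cO(j,0)$ on $F_z\times F'_z$. For $j\geq1$, the sheaf $\Omega^h_{F_z}(h+j)$ has cohomology only in degree $0$, by \eqref{bott}. Since $h+i-b\geq i-b$, the sheaf $\Omega^i_{F'_z}(h+i-b)$ has cohomology only in degrees $0$ and $i$. By the K\"unneth formula, each of the displayed objects contributes only in degrees at most $i-(h+i)\leq0$.
\end{proof}

\begin{proposition}\label{prop:components}
For $1\leq j\leq a-b$, let $g_j\in\sD(Z)$ be the component of $\cO_x$ belonging to $\Phi_{-j}$. Then $g_j$ is supported at $z$ and lies in $\sD^{\leq0}(Z)$.
\end{proposition}

\begin{proof}
The filtration of $\cO_x$ is given by triangles
\[
\Psi G_x\to\cO_x\to d_1\to\Sigma\Psi G_x,\qquad
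\Phi_{-j}g_j\to d_j\to d_{j+1}\to\Sigma\Phi_{-j}g_j,
\]
where $d_j\in\langle\Phi_{b-a}\sD(Z),\ldots,\Phi_{-j}\sD(Z)\rangle$ and $g_j=\rho_*\iota^!(d_j\otimes L^j)$. By Lemma~\ref{lem:K}, $d_1\in\sK$. We show that if $d_j\in\sK$, then $g_j$ has the stated properties and $d_{j+1}\in\sK$.

Since $d_j$ is supported on $F_z$, the object $g_j$ is supported at $z$. For $g\in\sD(Z)$ we have
\[
\RG(X,\Phi_mg\otimes L^j)=\RG\bigl(Z,g\otimes\rho_*\iota^*L^{m+j}\bigr).
\]
This equals $\RG(Z,g)$ if $m=-j$. It vanishes if $b-a\leq m<-j$, because then $-a\leq m+j\leq-1$. Therefore $\RG(X,d_{j+1}\otimes L^j)=0$, and the second triangle gives
\[
\RG(Z,g_j)\simeq\RG(X,d_j\otimes L^j).
\]
The right-hand side has no cohomology in positive degrees. The cohomology sheaves of $g_j$ have finite length, so $g_j\in\sD^{\leq0}(Z)$.

Consequently, $\Phi_{-j}g_j$ is an iterated extension of nonnegative shifts of $\cO_{F_z}(-j)$. This sheaf lies in $\sK$: for $j'\geq1$ we have $j'-j\geq-a$, so $\cO_{\bP^a}(j'-j)$ has no higher cohomology. Thus $\Phi_{-j}g_j\in\sK$, and hence $d_{j+1}\in\sK$.
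\end{proof}

\subsection{The glued heart}

\begin{proof}[Proof of Theorem~\ref{thm:flip}]
Let $T_Z$ be a tilting bundle on $Z$. Let $\sU$ be the aisle glued from $T'$ and $a-b$ copies of $T_Z$ along the decomposition of Theorem~\ref{thm:sod}. The objects $\Phi_mT_Z$ are sheaves. The aisle $\sU_{T_Z}$ contains $\cO_z$, so by Proposition~\ref{prop:components} it contains all the components $g_j$. Hence, for $m\geq0$,
\begin{equation}\label{test}
\Sigma^m\cO_x\in\sU\iff\Hom(T',\Sigma^sG_x)=0\text{ for all }s>m.
\end{equation}
By adjunction, we also have
\begin{equation}\label{adj}
\Hom(\Psi T',\Sigma^s\cO_x)\simeq\Hom(T',\Sigma^sG_x).
\end{equation}
For $x\notin F$, this group vanishes unless $s=0$. For $x\in F_z$, Lemma~\ref{lem:G} shows that it vanishes whenever the groups
\begin{equation}\label{groups}
H^{s+i}\bigl(F'_z,\,T'^\vee\otimes\Omega^i_{F'_z}(i-b)\bigr),\qquad0\leq i\leq b,
\end{equation}
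all vanish.

(1) The coefficient sheaf in \eqref{groups} is a direct sum of sheaves $\Omega^i(t)$ with $i-b\leq t\leq i$. By \eqref{bott}, it has cohomology only in degree $i$. So \eqref{adj} vanishes for all $s\neq0$ and all $x$. Then $\Psi T'$ is a vector bundle by Lemma~\ref{lem:points}(2), and $\cO_x\in\sU$ for all $x$ by \eqref{test}. Corollary~\ref{cor:criterion}(1) provides a tilting bundle $T$ with $\sU_T=\sU$.

Moreover, $\Psi T'\in\sU$. By semiorthogonality and the definition of $\sU$, we have $\Hom(\Psi T',\Sigma^s\sU)=0$ for $s>0$. Hence $T\oplus\Psi T'$ is also a tilting bundle.

(2) Replace $T'$ by its twist by a high power of an ample line bundle. By relative Serre vanishing for $F'\to Z$, base change, and Serre duality on the fibres, we can arrange that \eqref{groups} vanishes for all $z$ unless $s+i=b$. Then, for $x\in F$, the group \eqref{adj} vanishes unless $0\leq s\leq b$. Lemma~\ref{lem:points}(1) gives $\Psi T'\in\sD^{\leq0}(X)$. By \eqref{test}, we have $\Sigma^b\cO_x\in\sU$ for $x\in F$ and $\cO_x\in\sU$ for $x\notin F$. As $F$ has codimension $b+1$, Corollary~\ref{cor:criterion}(2) applies.
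\end{proof}

\begin{corollary}[Theorem~\ref{A}]\label{cor:blow-up}
Let $Z\subset X'$ be smooth projective varieties with tilting bundles. Then the blow-up of $X'$ along $Z$ has a tilting bundle. It can be chosen to contain the pullback of any given tilting bundle on $X'$ as a direct summand.
\end{corollary}

\begin{proof}
We may assume that $Z$ has codimension at least two. The blow-up is then a standard flip with $b=0$. The fibres $F'_z$ are points, so the condition in Theorem~\ref{thm:flip}(1) is automatic.
\end{proof}

\begin{remark}
Hille and Perling \cite{HP14} use universal extensions to remove the first extension groups between exceptional sheaves. That construction is not available for the generators used in Theorem~\ref{thm:flip}(1) when $a>b\geq1$. Indeed, $\Phi_mT_Z$ is supported in codimension $b+1$ and $\Psi T'$ is locally free. So all extension groups from the former to the latter lie in degrees at least $b+1$. They cannot all vanish, because $\sD(X)$ is indecomposable.
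\end{remark}

\section{Wonderful models}\label{sec:wonderful}

In this section we iterate Corollary~\ref{cor:blow-up}, using the framework of Li \cite{Li}.

An \emph{arrangement} in a smooth projective variety $Y$ is a finite set $\cS$ of smooth proper subvarieties, any two of which are disjoint or intersect cleanly in a member of $\cS$. A subset $\cG\subseteq\cS$ is a \emph{building set} if, for each $S\in\cS$, the minimal members of $\cG$ containing $S$ meet transversally in $S$.

Let $\widetilde Y$ be the blow-up of $Y$ along a minimal member $C$ of $\cG$, with exceptional divisor $E$. For $S\in\cS$, let $\widetilde S$ be the preimage of $S$ if $S\subseteq C$, and the proper transform otherwise. By \cite[Proposition 2.8]{Li},
\begin{equation}\label{induced}
\{\widetilde S\mid S\in\cS\}\cup\{\widetilde S\cap E\mid\emptyset\neq S\cap C\neq S\}
\end{equation}
is an arrangement in $\widetilde Y$, with building set $\{\widetilde G\mid G\in\cG\}$. Repeating this step for the transforms of all members of $\cG$, in an order compatible with inclusion, produces the \emph{wonderful compactification} $Y_\cG$; see \cite[Section 2]{Li}.

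\begin{theorem}\label{thm:wonderful}
If $Y$ and all members of $\cS$ have tilting bundles, then $Y_\cG$ has a tilting bundle.
\end{theorem}

\begin{proof}
It suffices to see that the hypothesis survives one step. The variety $\widetilde Y$ has a tilting bundle by Corollary~\ref{cor:blow-up}. Let $S\in\cS$. If $S\cap C=\emptyset$, then $\widetilde S\simeq S$. If $S\subseteq C$, then $\widetilde S$ is a projective bundle over $S$. Otherwise $S\cap C\in\cS$. As the intersection is clean, $\widetilde S$ is the blow-up of $S$ along $S\cap C$, and $\widetilde S\cap E$ is a projective bundle over $S\cap C$. So every member of \eqref{induced} has a tilting bundle, by Corollary~\ref{cor:blow-up} and Example~\ref{ex:bundle}.
\end{proof}

\begin{corollary}[Theorem~\ref{B}]\label{cor:examples}
The following varieties have tilting bundles:
\begin{enumerate}
\item the wonderful model of any arrangement of linear subspaces of $\bP^N$, for any building set;
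\item the moduli space $\Mbar_{0,n}$, for $n\geq3$;
\item the Fulton--MacPherson space $X[n]$, if $X$ has a tilting bundle.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the members of the arrangement are projective spaces. By Kapranov's construction \cite{Kapranov}, $\Mbar_{0,n}$ is the wonderful model whose building set consists of the proper linear spans of $n-1$ general points of $\bP^{n-3}$. So (2) is a special case of (1).

The space $X[n]$ of \cite{FM} is the wonderful compactification for the arrangement of polydiagonals in $X^n$, with the diagonals as building set \cite[Section 4]{Li}. Each polydiagonal is a power of $X$, and external products of tilting bundles are tilting. This gives (3).
\end{proof}

\section{Toric varieties}\label{sec:toric}

In this section we prove Theorem~\ref{C}. We show that a toric variety of Picard number three is at most one standard flip away from a tower of projective bundles. We then find a tilting bundle on the tower which satisfies the condition of Theorem~\ref{thm:flip}(1).

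\subsection{Batyrev's classification}
Let $X$ be a smooth projective toric variety. A set of ray generators of its fan is a \emph{primitive collection} if it does not span a cone but all its proper subsets do. For a set $S$ of ray generators, write $\sigma(S)$ for their sum.

If the Picard number is at most two, then $X$ is a projective space or a projective bundle over one \cite{Kleinschmidt}. The next case is as follows.

\begin{theorem}[{\cite[Corollary 4.4, Theorems 5.7 and 6.6]{Batyrev}}]\label{thm:batyrev}
Suppose $X$ has Picard number three. Then either $X$ is an iterated projective bundle over a projective space, or its ray generators split into nonempty sets $R_i$, for $i\in\bZ/5$, such that the primitive collections are the five sets $R_i\cup R_{i+1}$. In the second case, the numbering can be chosen so that
\begin{align*}
\sigma(R_0)+\sigma(R_1)&=\textstyle\sum_{v\in R_2\cup R_3}m_vv+\sigma(R_3),&
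\sigma(R_1)+\sigma(R_2)&=\sigma(R_4),\\
\sigma(R_4)+\sigma(R_0)&=\textstyle\sum_{v\in R_2\cup R_3}m_vv,&
\sigma(R_3)+\sigma(R_4)&=\sigma(R_1),
\end{align*}
and $\sigma(R_2)+\sigma(R_3)=0$, for some integers $m_v\geq0$.
\end{theorem}

Assume that we are in the second case, and set
\[
(A,B_0,B_1,C_0,C_1)=
\begin{cases}
(R_4,R_0,R_1,R_3,R_2)&\text{if }|R_4|\leq|R_1|+|R_2|,\\
(R_1,R_0,R_4,R_2,R_3)&\text{otherwise.}
\end{cases}
\]
Put $B=B_0\cup B_1$, $C=C_0\cup C_1$ and $M=B_1\cup C_1$. In both cases $|A|\leq|M|$, the primitive collections are
\[
B,\qquad C,\qquad M,\qquad A\cup B_0,\qquad A\cup C_0,
\]
and there are integers $n_v\geq0$ such that
\begin{equation}\label{relations}
\sigma(A)-\sigma(M)=0,\qquad\sigma(B)-\sum_{v\in C}n_vv=0,\qquad\sigma(C)=0.
\end{equation}
The coefficients of a generator $v$ in these three relations are
\begin{equation}\label{degrees}
\begin{array}{c|ccccc}
v\in&A&B_0&B_1&C_0&C_1\\\hline
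\deg v&(1,0,0)&(0,1,0)&(-1,1,0)&(0,-n_v,1)&(-1,-n_v,1).
\end{array}
\end{equation}
The vectors from $A$, $B_0$ and $C_0$ give a unitriangular minor. So \eqref{relations} is a basis of the lattice of relations, and \eqref{degrees} lists the degrees of the Cox coordinates $x_v$. For a set $S$ of generators, we write $x_S=(x_v)_{v\in S}$.

\subsection{The flip}
Define
\[
X'=\{x_A\neq0,\ x_B\neq0,\ x_C\neq0\}/\mathbb{G}_m^3,
\]
where the action has weights \eqref{degrees}. This is a tower of projective bundles $X'\to Y\to\bP^{|A|-1}$, with fibres $\bP^{|C|-1}$ and $\bP^{|B|-1}$. Put $a=|M|-1$ and $b=|A|-1$.

\begin{lemma}\label{lem:toric-flip}
The varieties $X$ and $X'$ are related by a standard flip of type $(a,b)$ over a projective bundle $Z$ over a projective space. The line bundle $\cO(i,j,k)$ on $X'$ restricts to $\cO(i)$ on each fibre $F'_z$.
\end{lemma}

\begin{proof}
The fans of $X$ and $X'$ lie in the same lattice, and each maximal cone is spanned by the complement of a triple of generators. For $X'$, the triples are those in $A\times B\times C$. For $X$, they are the triples meeting all five primitive collections. Both lists contain the triples in $A\times B\times C$ which meet $M$. The remaining triples are:
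\begin{itemize}
\item for $X'$, those in $A\times B_0\times C_0$, which give the maximal cones containing $M$;
\item for $X$, those in $M\times B_0\times C_0$, which give the maximal cones containing $A$.
\end{itemize}
Subdivide both fans at $w=\sigma(A)=\sigma(M)$. In each case, these remaining cones are replaced by the cones spanned by $w$ and the complement of a quadruple in $A\times M\times B_0\times C_0$. So the blow-up of $X$ along $F=\{x_A=0\}$ is the blow-up of $X'$ along $F'=\{x_M=0\}$. If $|A|=1$, then $w\in A$ and the first blow-up is trivial.

Let $Z=\{x_{B_0}\neq0,\ x_{C_0}\neq0\}/\mathbb{G}_m^2$, formed with the last two rows of weights. This is a projective bundle over $\bP^{|B_0|-1}$. The first factor of $\mathbb{G}_m^3$ acts with weight $1$ on $x_A$, with weight $-1$ on $x_M$, and trivially on the other coordinates. Hence $F'=\bP^b\times Z$, and $\cO(i,j,k)$ restricts as claimed.

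Similarly, $F$ is the $\bP^a$-bundle over $Z$ with fibre coordinates $x_M$. Its normal bundle is $\cO(1,0,0)^{\oplus(b+1)}$, so the exceptional divisor is $\bP^b\times F=F\times_ZF'$. Finally, take $L=\cO(-1,0,0)$.
\end{proof}

The following collection is of the type constructed in \cite{CMR}.

\begin{lemma}\label{lem:box}
The direct sum $T'$ of the line bundles $\cO(-i,-j,-k)$, for $0\leq i<|A|$, $0\leq j<|B|$ and $0\leq k<|C|$, is a tilting bundle on $X'$.
\end{lemma}

\begin{proof}
It generates by the projective bundle formula \cite{Orlov}. It remains to show that $\cO(i,j,k)$ has no higher cohomology when $i>-|A|$, $j>-|B|$ and $k>-|C|$.

Its derived direct image on $Y$ is zero if $k<0$. If $k\geq0$, it is a direct sum of line bundles $\cO(i',j')$, one for each monomial of degree $k$ in $x_C$. By \eqref{degrees}, $i'\geq i$ and $j'\geq j$. In the same way, the derived direct image of $\cO(i',j')$ on $\bP^{|A|-1}$ is zero or a direct sum of line bundles of degree at least $i'>-|A|$. These have no higher cohomology.
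\end{proof}

\begin{theorem}[Theorem~\ref{C}]\label{thm:toric}
Every smooth projective toric variety of Picard number at most three has a tilting bundle.
\end{theorem}

\begin{proof}
Iterated projective bundles over projective spaces have tilting bundles by Example~\ref{ex:bundle}. So we may assume that we are in the second case of Theorem~\ref{thm:batyrev}. Consider the flip of Lemma~\ref{lem:toric-flip}; its base $Z$ has a tilting bundle. The summands of the bundle $T'$ of Lemma~\ref{lem:box} restrict to $\cO(-b),\ldots,\cO$ on the fibres $F'_z$. Now apply Theorem~\ref{thm:flip}(1).
\end{proof}

The varieties of \cite{Efimov} have no full exceptional collection of line bundles. On them, every tilting bundle must therefore have an indecomposable summand of rank at least two.

\begin{corollary}\label{cor:toric-blow-up}
Let $X$ be obtained from a smooth projective toric variety of Picard number at most three by a sequence of blow-ups along orbit closures. Then $X$ has a tilting bundle. In particular, every smooth complete toric variety receives a birational toric morphism from a smooth projective toric variety with a tilting bundle.
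\end{corollary}

\begin{proof}
We show by induction that every orbit closure, including the whole variety, has a tilting bundle. Passing to an orbit closure does not increase the Picard number, so Theorem~\ref{thm:toric} starts the induction.

Consider an orbit closure in the next blow-up. If it is not contained in the exceptional divisor, it is the blow-up of an orbit closure along a possibly empty orbit closure. Otherwise it is a projective bundle over an orbit closure. So Corollary~\ref{cor:blow-up} and Example~\ref{ex:bundle} give the inductive step.

For the last statement, identify the lattice of the given variety with that of $\bP^n$. Some iterated star subdivision of the fan of $\bP^n$ along two-dimensional cones refines the given fan \cite{DP}.
\end{proof}

\begin{remark}\label{rem:limit}
For an arbitrary smooth projective toric variety, the decomposition in \cite{Kawamata} passes through many flips, in general between stacks. Even if all of them are standard, the tilting bundle produced at one stage need not satisfy the condition of Theorem~\ref{thm:flip}(1) at the next. Part (2) then gives only a sheaf, to which the theorem cannot be applied again. The existence of tilting bundles on all smooth projective toric varieties is therefore not settled here.
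\end{remark}

\end{document}
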